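\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\uU}{\underline U}
\newcommand{\hh}{\mathsf h}
\newcommand{\qq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Large BV solutions and inviscid limits]{Well-posedness of large BV solutions of the isentropic Euler system in the class of vanishing physical viscosity limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every BV entropy solution of the 1D isentropic Euler system that stays away from vacuum is unique and stable among inviscid limits of the Navier-Stokes equations with finite-energy data. Neither its shocks nor its total variation need be small, and its waves may interact. The result holds for every $\gamma>1$ and for viscosities that include all nonnegative powers of the density. Kang and Vasseur proved it for the Riemann solution made of two small shocks; it was later obtained for small BV solutions and for a single large shock. The main new ingredient is a rigidity theorem for dissipation-free solutions in a half-plane, which allows vacuum and unbounded states. It lets us construct the shifts of the $a$-contraction method after the viscosity has been sent to zero.
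\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the barotropic Navier-Stokes system in Eulerian coordinates,
\begin{equation}\label{NS}
\rho_t+m_y=0,\qquad m_t+(\rho u^2+p)_y=\nu(\mu(\rho)u_y)_y,\qquad t>0,\ y\in\R,
\end{equation}
where $m=\rho u$, $p=\rho^\gamma$ and $\gamma>1$. The viscosity $\mu$ is smooth and positive on $(0,\infty)$, and
\begin{equation}\label{mu}
\mu(\rho)\le C\Big(1+\int_1^{\max(1,\rho)}\frac{\mu(s)}s\,ds\Big).
\end{equation}
Every law $\mu=b\rho^\alpha$ with $\alpha\ge0$ qualifies. With $U=(\rho,m)$ and $\Pi=\rho u^2+p$, the formal limit $\nu\to0$ is the Euler system
\begin{equation}\label{Eu}
\rho_t+m_y=0,\qquad m_t+\Pi_y=0.
\end{equation}

Kang and Vasseur \cite{KV2} showed that a Riemann solution of \eqref{Eu} made of two small shocks is unique, and stable up to shifts, among inviscid limits of \eqref{NS}, when $0<\alpha\le\gamma\le\alpha+1$. We extend this from one wave pattern to all BV solutions without vacuum, with no smallness condition.

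The energy is $\eta=\frac12\rho u^2+e(\rho)$, where $e=p/(\gamma-1)$, and its flux is $q=u(\eta+p)$. Relative to a state $W$ they are
\[
\eta(U|W)=\tfrac12\rho(u-u_W)^2+e(\rho|\rho_W),\qquad q(U;W)=u\,\eta(U|W)+(p-p_W)(u-u_W),
\]
where $f(a|b)=f(a)-f(b)-f'(b)(a-b)$. Fix end states $U_\pm$ and a smooth function $\uU$ with positive density that equals $U_\pm$ for $\pm y\ge1$. A datum $U^0$ has finite energy if $\int\eta(U^0|\uU)<\infty$; it may be unbounded and contain vacuum. A family $U_0^\nu$ is \emph{adapted} to $U^0$ if $U_0^\nu\to U^0$ in $L^1_{\rm loc}$ and
\begin{equation}\label{data}
\int\eta(U_0^\nu|\uU)\,dy\to\int\eta(U^0|\uU)\,dy,\qquad
\sup_\nu\,\nu^2\int\frac{\mu(\rho_0^\nu)^2|\partial_y\rho_0^\nu|^2}{(\rho_0^\nu)^3}\,dy<\infty .
\end{equation}
Slow truncation and mollification produce such a family. We consider solutions $U^\nu$ of \eqref{NS} on $[0,T]$ with these data, such that
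\[
\rho-\underline\rho,\ u-\underline u\in L^\infty(0,T;H^1),\qquad u-\underline u\in L^2(0,T;H^2),\qquad\inf\rho>0 .
\]
We take them as given. See \cite{MV,KVex} for their existence, which holds in particular for constant $\mu$. An \emph{inviscid limit with datum $U^0$} is a distributional limit of $U^\nu$ along a sequence $\nu\to0$.

\subsection{Main results}
A \emph{BV solution} on $[0,T)$ is a weak solution $\bar U\in L^\infty(0,T;BV(\R))$ of \eqref{Eu} with $\eta_t+q_y\le0$, $\inf\bar\rho>0$ and $\bar U(0)-\uU\in L^2$. It is Lipschitz in time for the $L^1$ distance.

\begin{theorem}\label{T1}
Assume $\gamma>1$ and \eqref{mu}. Let $\bar U$ be any BV solution on $[0,T)$.

(i) For every family adapted to $\bar U(0)$, $U^\nu\to\bar U$ in $L^1_{\rm loc}$ as $\nu\to0$.

(ii) Let $U_k$ be inviscid limits whose data satisfy $\int\eta(U_k^0|\bar U(0))\,dy\to0$. Then, for every $T'<T$,
\[
\esssup_{0<t<T'}\int_\R\eta\big(U_k(t)|\bar U(t)\big)\,dy\to0 .
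\]
\end{theorem}

For a short time the BV solution need not be given in advance, and the stability is quantitative. Let $\mathcal D$ be the set of $\bar U^0\in BV$ with $\inf\bar\rho^0>0$ and $\bar U^0-\uU\in L^2$, such that no jump of $\bar U^0$ has a Riemann solution containing vacuum.

\begin{theorem}\label{T2}
For each $\bar U^0\in\mathcal D$ there are $T_0,c,C>0$ and a BV solution $\bar U$ on $[0,T_0)$ with datum $\bar U^0$, all independent of $\mu$, with the following property. Let $U$ be an inviscid limit on $(0,T)$, $T\le T_0$, with $\E_0:=\int\eta(U^0|\bar U^0)\,dy\in(0,c]$. Then there are step functions $W(t)$, of total variation at most $C$, such that for a.e.\ $t$
\begin{equation}\label{holder}
\int\eta(U(t)|W(t))\,dy\le C\E_0,\qquad \int|W(t)-\bar U(t)|^2dy\le C\big(\E_0+\sqrt{t\E_0}\big).
\end{equation}
Moreover $\int\eta(U(t)|\bar U(t))\,dy\le C(\E_0+\sqrt{t\E_0})$.
\end{theorem}

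The function $W$ plays the role of $\bar U$ with shifted waves. For comparison with \cite[Theorem 1.1]{KV2}, we record the case of two shocks in Lagrangian form. Let $(v^\nu,u^\nu)$ be $(1/\rho^\nu,u^\nu)$ as a function of $t$ and of the mass coordinate $x$ based at $(t,y)=(0,0)$. Let $Q(v)=v^{1-\gamma}/(\gamma-1)$.

\begin{theorem}\label{T3}
Let $\bar U$ be a Riemann solution made of two shocks of any strength, with Lagrangian speeds $\kappa_1<0<\kappa_2$. Let $U^0$ have finite energy, and set $\E_0=\int\eta(U^0|\bar U(0))\,dy$. For any adapted family, a subsequence of $(v^\nu,u^\nu)$ converges in the sense of measures to $(v_\infty,u_\infty)$. Write $v_\infty(t)=v_a\,dx+v_s(t)$ with $v_s$ singular. There are Lipschitz shifts with $|\dot X_i|\le|\kappa_i|/2$ and $|X_i(t)|\le C\sqrt{t\E_0}$ such that, for a.e.\ $t<T$,
\[
\int\Big(\tfrac12|u_\infty-\bar u^{X}|^2+Q(v_a|\bar v^{X})\Big)dx+v_s(t)(\R)\le C\E_0 .
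\]
Here $(\bar v^X,\bar u^X)$ is the Riemann solution with its shocks placed at $\kappa_it+X_i(t)$, and $C$ depends only on $\gamma$ and $U_\pm$.
\end{theorem}

\begin{remark}
1. The order $\sqrt{t\E_0}$ is optimal. Add a small constant $\eps$ to the velocity ahead of a shock, on an interval of length $Ct$. Then $\E_0\sim\eps^2t$, and by Theorem \ref{T1} the shock of the inviscid limit is displaced by a distance of order $\eps t$ at time $t$.

2. In \cite{KV2} the data are prepared through the convergence of the Bresch-Desjardins entropy relative to a viscous profile. Condition \eqref{data} asks instead that the physical energy converge and that this entropy stay bounded.

3. We do not prove that large BV solutions exist for all time, and we obtain no rate in $\nu$. Beyond the time $T_0$, the stability of a general BV solution is qualitative.
\end{remark}

Sections \ref{back} and \ref{over} describe earlier work and the plan of the proof. Section \ref{lim} treats the limit $\nu\to0$, and Section \ref{half} proves the rigidity theorem. The shifts are built in Section \ref{shift}, and the front tracking estimates are in Section \ref{front}. Section \ref{end} proves the three theorems.

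\section{Background and previous results}\label{back}

Bianchini and Bressan \cite{BB} obtained small BV solutions as limits of artificial viscosity approximations and left the case of physical viscosity open. For constant $\mu$, Chen and Perepelitsa \cite{CP} proved that a subsequence of solutions of \eqref{NS} converges to a weak solution of \eqref{Eu}. Their method does not identify the limit.

The identification of limits with shocks has relied on the relative entropy of Dafermos and DiPerna \cite{Da,Di}, combined with weights and shifts \cite{KVa}. Kang and Vasseur treated one small shock \cite{KV1}, then two \cite{KV2}. Chen, Kang and Vasseur \cite{CKaV} reached all BV solutions of small variation, for $\mu$ comparable to $1+\rho^\alpha$ with $\alpha$ in a restricted range. Mei and Yuan \cite{MY} treated a single shock of any strength for $0<\alpha\le\gamma$, with a shift of order $\sqrt{t\E_0}$. See also \cite{LWW} for two colliding shocks of one family. These works compare $U^\nu$ with viscous profiles, which do not appear in our proof.

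For \eqref{Eu} itself, Chen, Krupa and Vasseur \cite{CKrV} introduced front tracking with shifts, using the weights of \cite{GKV}. Chen, Faile and Krupa \cite{CFK} made it quantitative by combining a bound on the shifts with the $L^1$ theory. We follow this scheme. In those papers the reference solution has small variation, and the other solution is assumed to be bounded and to have strong traces. Neither property is known for inviscid limits of \eqref{NS}.

Talamini \cite{Ta}, following \cite{AMT}, derived strong traces for bounded finite-entropy solutions of strictly hyperbolic $2\times2$ systems from a Liouville theorem in a half-plane. We make the same reduction. Vacuum and large states require a different argument in the half-plane, and our conclusion is weaker than a strong trace. Our $L^1$ estimate combines ideas from \cite{BLY,HL} with the treatment of large waves in \cite{BC,Le,LT}.

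\section{An overview of the proof}\label{over}

{\it Step 1: The limit.} Every inviscid limit satisfies the local energy inequality. Its weak entropies produce finite measures, and large states carry little energy, flux or production (Proposition \ref{Plim}).

{\it Step 2: Blow-up along a curve.} Zooming in on a Lipschitz curve gives, on each side, a solution that conserves all weak entropies. We take the potentials of mass and momentum as coordinates, which collapses the vacuum. An explicit complex entropy then has a potential with positive Jacobian, and this forbids oscillation at all scales. So some blow-up is a constant or a single shock (Proposition \ref{Pblow}).

{\it Step 3: The shifts.} At such a point, the fronts of a step function have velocities for which the weighted relative energy decreases, up to a small error. The points without such velocities form a countable union of compact sets, each negligible on every Lipschitz curve. This suffices to construct the shifts (Proposition \ref{Pshift}).

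{\it Step 4: Front tracking.} A BV function is locally a small perturbation of Riemann data. For a short time we can therefore follow any limit by shifted fronts, and compare two such approximations in $L^1$. A continuation argument covers the lifespan of $\bar U$.

\section{Properties of the inviscid limits}\label{lim}

\subsection{Weak entropies}
Set
\[
\theta=\frac{\gamma-1}2,\qquad n=\frac{3\gamma-1}{2\gamma-2}>\frac32,\qquad z=\frac{\sqrt\gamma}\theta\rho^\theta,\qquad r=|u|+z,
\]
with $r=0$ at vacuum. The characteristic speeds are $\lambda_{1,2}=u\mp\theta z$ and the Riemann invariants are $w_{1,2}=u\mp z$. For $W,W'$ in a compact set without vacuum and all $U$,
\begin{equation}\label{tri}
|U-W|\le C\big(\eta+\sqrt\eta\big)(U|W),\qquad \eta(U|W')\le C\big(\eta(U|W)+|W-W'|^2\big).
\end{equation}

Let $\br\psi$ and $\br\psi_1$ be the means of $\psi(u+zs)$ over $s\in(-1,1)$, for the probability densities proportional to $(1-s^2)^{n-2}$ and $(1-s^2)^{n-1}$. Then $z\br{\psi'}_1=(2n-1)\br{s\psi}$. The weak entropy pairs \cite{LPT} are
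\[
\eta^\psi=\rho\br\psi,\qquad q^\psi=u\eta^\psi+\theta\rho z\br{s\psi}=u\eta^\psi+p\br{\psi'}_1 .
\]
The choices $\psi(\xi)=1,\xi,\xi^2/2$ give mass, momentum and energy. We use three facts.

(E1) If $\psi$ is bounded with compact support, the pair vanishes unless $|u|\le C+z$, and $|\eta^\psi|\le C\rho(1+z)^{-1/2}$, $|q^\psi|\le C\rho(1+z)^{1/2}$. This holds because $(1-s^2)^{n-2}\in L^2$.

(E2) If $\psi$ is odd, nondecreasing and zero on $[-M,M]$, then
\[
q^\psi\ge cM|\eta^\psi|,\qquad q^\psi\ge c\rho r\,\psi(3r/4).
\]
To see this, let $u,s\ge0$, $A=\psi(u+zs)$ and $B=\psi(u-zs)$. Then $A\ge|B|$ and $B$ has the sign of $u-zs$, so $u(A+B)+\theta zs(A-B)\ge c(u+zs)A$. We write $\psi_M^\sharp=\sgn(\xi)(|\xi|-M)_+^2$.

(E3) The function $\phi_M=\min\big(1,(2\log|\xi|/\log M-1)_+\big)$ vanishes for $|\xi|\le\sqrt M$, equals $1$ for $|\xi|\ge M$, and satisfies $|\br{s\phi_M}|\le C/\log M$. Indeed $s\mapsto\log|\frac{b+s}{b-s}|$ is bounded in $L^2(0,1)$ uniformly in $b\in\R$.

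\subsection{Compactness}
The following is proved in \cite[Sections 5--8]{CP}.

\begin{theorem}\label{CC}
Suppose that $\rho_k^{\gamma+1}+\rho_kr_k^3$ is bounded in $L^1_{\rm loc}$ of an open set, and that $\eta^\psi(U_k)_t+q^\psi(U_k)_y$ is precompact in $H^{-1}_{\rm loc}$ for each $\psi\in C_c^2$. Then a subsequence of $(\rho_k,m_k)$ converges a.e.
\end{theorem}

By (E1), the first hypothesis bounds these pairs in $L^{2+c}_{\rm loc}$. By Murat's lemma, the second then holds if the productions are bounded measures up to terms that tend to zero in $H^{-1}_{\rm loc}$.

The mass coordinate is defined by $dx=\rho\,dy-m\,dt$. It is monotone in $y$, so its local oscillation is bounded by local $L^1$ norms of $(\rho,m)$. Testing a smooth conservation law $\hh_t+\qq_y=0$ with $\chi x$, $\chi\in C_c^\infty$, gives
\begin{equation}\label{inter}
\iint\chi(\rho\qq-m\hh)=-\iint x(\chi_t\hh+\chi_y\qq).
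\end{equation}
Apply this to the mollified momentum equation of a weak solution of \eqref{Eu}. Since $\rho_\eps\Pi_\eps\ge m_\eps^2$, Fatou's lemma shows that a local bound on $\rho r^3$ implies one on $\rho^{\gamma+1}$.

\subsection{The class of limits}
Let $\A_T$ be the class of weak solutions of \eqref{Eu} on $(0,T)\times\R$ with the following properties.

(A1) $\int\eta(U(t)|\uU)\,dy$ is essentially bounded, and as $M\to\infty$
\[
\esssup_t\int\rho r^2\one_{r\ge M}\,dy+\sup_{b\in\R}\int_0^T\!\!\int_b^{b+1}\rho r^3\one_{r\ge M}\,dy\,dt\to0 .
\]

(A2) There are finite measures $\pi_M$, $M=0,1,\dots$, whose masses tend to zero, such that $|\eta^\psi_t+q^\psi_y|\le\|\psi''\|_\infty\pi_M$ whenever $\psi''\in L^\infty$ vanishes on $(-M,M)$.

(A3) $\eta_t+q_y\le0$.

\smallskip
For $\psi''\in L^\infty$, the map $t\mapsto\eta^\psi(U(t))$ has a representative on $[0,T)$ that is weakly right-continuous in $L^1_{\rm loc}$. We always use it, so that $\int\eta(U(t)|W)\,dy$ is defined for every $t$. By (A1), the mean of $|q(U;U_\pm)|$ over $R<\pm y<2R$ tends to zero as $R\to\infty$. So the balance laws below can be integrated over $\R$. BV solutions belong to $\A_T$ by the chain rule.

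\begin{proposition}\label{Plim}
Every sequence $U^\nu$, $\nu\to0$, with adapted data has a subsequence that converges in $L^1_{\rm loc}$ to some $U\in\A_T$. Moreover $U(0)=U^0$ and $\eta(U(0))\le\eta(U^0)$.
\end{proposition}

\begin{proof}
{\it Step 1: Energy bounds.} Let $\tau=\nu\mu u_y$. The effective velocity $h=u+\nu\mu\rho_y/\rho^2$ of \cite{BD} satisfies $\rho(h_t+uh_y)+p_y=0$. Let $E(t)$ be the sum of $\int\eta(\cdot|\uU)$ evaluated at $(\rho,\rho u)$ and at $(\rho,\rho h)$. Multiplying the two velocity equations by $u-\underline u$ and $h-\underline u$ gives
\[
E'+\int\nu\mu\,(\tfrac12u_y^2+z_y^2)\,dy\le C(1+E+\|\nu\mu\|_\infty).
\]
Since $\nu\partial_y\int_1^\rho\mu(s)\,ds/s=\rho(h-u)$, assumption \eqref{mu} gives, for large $M$,
\[
\|\nu\mu\|_\infty\le C_M\nu+C\int_{\rho>M}\rho|h-u|\,dy\le C_M\nu+CM^{-\theta}E .
\]
So $E$ and $\iint\nu\mu(u_y^2+z_y^2)$ are bounded, $\|\nu\mu\|_\infty\to0$, and $\tau\to0$ in $L^2$. Now \eqref{inter} with $(\hh,\qq)=(m,\Pi-\tau)$ bounds $\rho^{\gamma+1}$ locally.

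{\it Step 2: Large states.} We have
\begin{equation}\label{ent}
\eta^\psi_t+q^\psi_y=(\br{\psi'}\tau)_y-\nu\mu\big(\br{\psi''}u_y^2+\br{s\psi''}u_yz_y\big).
\end{equation}
Write $\omega(M)$ for any quantity with $\lim_M\limsup_\nu\omega(M)=0$. By \eqref{data} and Scheff\'e's lemma the initial energy densities converge in $L^1$. Hence $\int\rho r^2\one_{r\ge M}\le\omega(M)$ at $t=0$. Integrate \eqref{ent} with $\psi''=\phi_M$ and $\psi=0$ near $0$. By (E3),
\[
\sup_t\int\rho r^2\one_{r\ge2M}\,dy+\iint\nu\mu\br{\phi_M}u_y^2\le\omega(M).
\]
So $\pi_M^\nu=\nu\mu\br{\phi_M}(u_y^2+|u_yz_y|)$ has mass $\omega(M)$. It bounds the last term of \eqref{ent} when $|\psi''|\le\one_{|\xi|\ge M}$. For $M\le1$ we replace $\phi_M$ by $1$.

Choose $N_\nu\to\infty$ with $N_\nu\|\tau\|_{L^2}\to0$, and let $\psi$ be odd with $\psi'=\min((|\xi|-M)_+,N_\nu)$. As in \cite{LPT}, integrate \eqref{ent} over $(0,T)\times(-\infty,y)$, and then over $y\in(b,b+1)$. By (E2),
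\[
\sup_b\int_0^T\!\!\int_b^{b+1}\rho r^2\min(r,N_\nu)\one_{r\ge2M}\le\omega(M).
\]

{\it Step 3: Passage to the limit.} Replace $U^\nu$ by vacuum where $r>N_\nu$. The new sequence has $\rho r^3$ locally bounded in $L^1$. By (E1), the pairs with $\psi\in C_c^2$ change by $o(1)$ in $L^2_{\rm loc}$, so Theorem \ref{CC} applies. By Step 2, $U^\nu$ has the same limit, and all $\eta^\psi,q^\psi$ with $\psi',\psi''$ bounded converge in $L^1_{\rm loc}$. Fatou's lemma gives (A1).

Let $\pi_M$ be a weak limit of $\pi_M^\nu$. Then (A2) holds when $\psi'$ is bounded. In general, replace $\psi''$ by $(1-\phi_N)\psi''$ and let $N\to\infty$, using (A1). For $\psi''=1-\phi_N$, the production is at most $C\pi_0/\log N$ by (E3), also at $t=0$. This gives (A3) and the initial inequality.
\end{proof}

\section{Solutions without dissipation in a half-plane}\label{half}

Let $H=\{(t,y):y>0\}$. We call $U$ a \emph{half-plane solution} if:

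(H1) $\eta^\psi_t+q^\psi_y=0$ in $H$ whenever $\psi''\in L^\infty$;

(H2) $\int_{t_1}^{t_2}(\rho r^3\one_{r\ge M})(t,y)\,dt\le\eps_M(t_2-t_1+y)$ for a.e.\ $y$ and all $t_1<t_2$, where $\eps_M\to0$;

(H3) the weak traces of $m$ and $\Pi$ on $y=0$ are constants $\bar m$ and $\bar\Pi$.

\smallskip
The \emph{rescalings} $U(t_0+\ell t,\ell y)$ satisfy the same conditions with the same constants. By Theorem \ref{CC}, the set of solutions with given constants is compact for the convergence of all these $\eta^\psi,q^\psi$ in $L^1_{\rm loc}(\overline H)$.

\begin{proposition}\label{Phalf}
Some sequence of rescalings of a half-plane solution converges to a constant.
\end{proposition}

\subsection{New coordinates}
By \eqref{Eu} there is $\Theta$ with $\Theta_{yy}=\rho$, $\Theta_{ty}=-m$ and $\Theta_{tt}=\Pi$. It is convex, and $\det D^2\Theta=\rho p$. We normalize it by $\Theta(t,0)=\bar\Pi t^2/2$ and $\Theta_y(t,0)=-\bar mt$. If $\bar\Pi=0$, then $\Theta(\cdot,y)\le\frac12\Theta(0,2y)$ is constant by convexity, and $U$ is vacuum. So assume $\bar\Pi>0$. Set
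\[
X=(x_1,x_2)=(\Theta_y,-\Theta_t),\qquad N=x_1-\bar mx_2/\bar\Pi,\qquad H^*=\{(x_1,x_2):N>0\}.
\]

\begin{lemma}\label{Ldual}
We have $|X+t(\bar m,\bar\Pi)|\le Cy$ and $N\ge cy$. The map $X$ sends $\rho p\,dt\,dy$ to Lebesgue measure on $H^*$ and is injective off a null set of the former. So $U$ may be viewed as a function on $H^*$, with $\rho>0$ a.e. For Lipschitz $\psi$ with compact support, the form
\begin{equation}\label{form}
\omega^\psi=\big(\br\psi-u\br{\psi'}_1\big)dx_1+\br{\psi'}_1\,dx_2
\end{equation}
is closed in $H^*$. For $D\Subset H^*$, $M\,|\{r\ge M\}\cap D|\to0$ as $M\to\infty$, uniformly over rescalings.
\end{lemma}

\begin{proof}
{\it Step 1: Pointwise bounds.} By (H2), $D^2\Theta$ has bounded mean on every square based on $y=0$. The interior gradient estimate for convex functions gives the upper bound.

Let $\tilde\Theta(t,y)=\Theta(t+y\bar m/\bar\Pi,y)$. Then $N=\tilde\Theta_y$ vanishes at $y=0$ and is nondecreasing in $y$. If the lower bound fails, some rescaling has $\tilde\Theta(0,1)\le\eps^3$, with $\eps$ as small as we like. By convexity, for $y<1$,
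\[
\tfrac12\bar\Pi t^2\le\tilde\Theta(t,y)\le\frac{\bar\Pi t^2}{2(1-y)}+y\eps^3 .
\]
So $N\le C\eps^2$ on the box $|t|,y\le\eps$, and the image of this box has area $O(\eps^3)$. The mean of $\rho p$ on the box is therefore $O(\eps)$. By (H2) and H\"older's inequality, the mean of $\Pi$ tends to zero with $\eps$. This is impossible, because the upper bound gives $\int_{-\eps}^\eps\Pi\,dt\ge2\bar\Pi\eps-Cy$.

{\it Step 2: The Jacobians of the mollified maps $X_\eps$ are locally equi-integrable.} The quantity $\rho_\eps q^\psi_\eps-m_\eps\eta^\psi_\eps$ is the average of $\frac12\rho\tilde\rho B^\psi$ over pairs of nearby states $U,\tilde U$, where
\[
B^\psi=(u-\tilde u)\big(\br\psi(U)-\br\psi(\tilde U)\big)+\frac p\rho\br{\psi'}_1(U)+\frac{\tilde p}{\tilde\rho}\br{\psi'}_1(\tilde U).
\]
For $\psi=\xi$ this quantity is $\det DX_\eps$, and $B:=B^\xi=(u-\tilde u)^2+c(z^2+\tilde z^2)$. Now let $\psi$ be odd with $\psi'=\phi_M$. Since $\partial_u\br\psi=\br{\phi_M}$ and $\partial_z\br\psi=\br{s\phi_M}$, (E3) gives
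\[
B^\psi\ge(B-CM\sqrt B)_+-CB/\log M .
\]
For this $\psi$ the right side of \eqref{inter} tends to zero as $M\to\infty$, uniformly in $\eps$. So the pairs with $B\ge CM^2$ contribute little to $\det DX_\eps$ in $L^1_{\rm loc}$. The other pairs contribute a bounded function.

{\it Step 3: Change of variables.} Thus $\det DX_\eps\to\rho p$ in $L^1_{\rm loc}$. By Step 1, $X_\eps$ has degree one over any compact subset of $H^*$ for small $\eps$. This identifies the image measure. Also, $X$ is injective on the set where $\Theta$ is twice differentiable with positive definite Hessian.

Let $\psi$ have compact support. If $\eta^\psi$ or $q^\psi$ is nonzero at $\tilde U$, then $r+\tilde r\le C(1+\sqrt B)$. So the wedge products of $dX_\eps$ with the closed form $\eta^\psi_\eps dy-q^\psi_\eps dt$ are bounded by $C(\rho_\eps^2+\det DX_\eps)$. We may therefore test this form with $\chi\circ X_\eps$, $\chi\in C_c^1(H^*)$, and let $\eps\to0$. Where $\rho>0$ we have $p\,dt=u\,dx_1-dx_2$, so that $\eta^\psi dy-q^\psi dt=\omega^\psi$. Hence $\omega^\psi$ is closed.

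In the same way \eqref{inter} becomes $\iint\chi\rho p\br{\psi'}_1=-\iint x_1(\chi_t\eta^\psi+\chi_yq^\psi)$. This extends to Lipschitz $\psi$ by dominated convergence, and to $\psi^\sharp_M$ by monotone convergence. As $\br{(\psi_M^\sharp)'}_1\ge cM$ for $r\ge2M$, (H2) gives the last assertion.
\end{proof}

We now work in $H^*$. For $\phi\ge0$, the Jacobian of the pair $(\omega^\phi,\omega^{\xi\phi})$ is
\begin{equation}\label{var}
(2n-1)\big(\br\phi\br{s^2\phi}-\br{s\phi}^2\big)\ge0.
\end{equation}
If $\phi(u+zs)\ge1$ for $1-\vartheta\le s\le1$, it is at least $c\vartheta^{2n}$. Let $\Phi$ be a Lipschitz map with Jacobian $J\ge0$, and let $D\subset D'$ be concentric discs whose radii differ by $l$. Stokes' formula on a well-chosen circle gives
\begin{equation}\label{iso}
\iint_DJ\le Cl^{-2}\Big(\iint_{D'}|\nabla\Phi|\Big)^2 .
\end{equation}

\begin{lemma}\label{Lbdd}
There is $M_0$ such that $r\le M_0$ a.e.
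\end{lemma}

\begin{proof}
We use a De Giorgi iteration. Take concentric discs $D_j\Subset H^*$ of radii $c(1+2^{-j})$, and let $M_j=M(2-2^{-j})$, $A_j=|\{r>M_j\}\cap D_j|$. Let $\phi$ be even and piecewise linear, zero for $|\xi|\le M_j$ and one for $|\xi|\ge(M_j+M_{j+1})/2$.

The forms $\omega^\phi=dx_1-\omega^{1-\phi}$ and $M^{-1}\omega^{\xi\phi}$ are closed and vanish where $r\le M_j$. They are bounded by $C2^j$, because $|\br{\phi'}_1|\le C2^j(M+z)^{-1}\one_{|u|\le2M+z}$, and likewise for $\xi(1-\phi)/M$. By \eqref{var}, their Jacobian is at least $C^{-j-1}/M$ where $r>M_{j+1}$. So \eqref{iso} gives $MA_{j+1}\le C^{j+1}(MA_j)^2$. By Lemma \ref{Ldual}, $MA_0$ is small for large $M$, and then $A_j\to0$. The same $M$ works for all rescalings.
\end{proof}

\subsection{A complex entropy}
By Lemma \ref{Lbdd}, $\omega^\psi$ is closed for every locally Lipschitz $\psi$. Let $|\xi|\le M_0$, $0<\delta\le1$, $\zeta=\xi-i\delta$ and $R=(w_1-\zeta)(w_2-\zeta)$. Euler's beta integral gives $\br{(\cdot-\zeta)^{2-2n}}=R^{1-n}$ and $\br{(\cdot-\zeta)^{-2n}}_1=R^{-n}$. Differentiating the first identity in $\zeta$, we find for $\psi=(\cdot-\zeta)^{1-2n}$
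\[
\omega^\psi=R^{-n}\big[(2nu-\zeta)\,dx_1-(2n-1)\,dx_2\big].
\]
Let $\Phi:H^*\to\mathbb C$ be a potential of $\delta^{n-1}\omega^\psi$, with Jacobian $J$. Set $f_\delta=\delta^{n-1}|R|^{-n}$ and $d=\min_j|w_j-\xi|$. Then
\begin{equation}\label{Jf}
|\nabla\Phi|\le Cf_\delta,\qquad J=(2n-1)\delta f_\delta^2,\qquad f_\delta\ge c_L/\delta\ \text{ where }d\le L\delta .
\end{equation}
One of $w_1,w_2$ is at distance at least $z$ from $\xi$. Hence
\begin{equation}\label{intxi}
\int f_\delta\,d\xi\le Cz^{-n},\qquad\int f_\delta\one_{d>L\delta}\,d\xi\le CL^{1-n}z^{-n}.
\end{equation}
Since $\rho p=cz^{4n-4}$ and $z$ is bounded, we also have
\begin{equation}\label{zn}
\iint_Ez^{-n}\,dx_1dx_2\le C|X^{-1}(E)|\qquad\text{for }E\subset H^*.
\end{equation}

We use the following result on mappings of finite distortion \cite{IS,KM}. {\it If a Lipschitz map on a disc satisfies $|\nabla\Phi|^2\le KJ$ with $K\in L^{1+c}$, $c>0$, then either it is constant or $J>0$ a.e.} We write $\av_D$ for the mean over $D$.

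\begin{lemma}\label{Llev}
Let $D\Subset D'\Subset H^*$ be concentric discs. Suppose that $\xi$ lies strictly between the essential infimum and supremum of $w_1$ on $D$, or of $w_2$ on $D$. Then $\av_{D'}f_\delta\ge\eps_0$ for all $\delta\le1$, where $\eps_0>0$ depends only on $M_0$, $\gamma$ and the ratio of the radii.
\end{lemma}

\begin{proof}
Scale $D'$ to unit area and suppose that $\iint_{D'}f_\delta<\eps_0$. We always have $f_{\delta/2}\le Cf_\delta$. Since $n>3/2$, there are $L$ and $\vartheta<2^{-1/2}$ such that $f_{\delta/2}\le\vartheta f_\delta$ where $d>L\delta/2$.

Let $\delta_j=2^{-j}\delta$. Let $D_j$ shrink from $D'$ to $D$ by steps of order $j^{-2}$, and set $l_j=\iint_{D_j}f_{\delta_j}$. Where $d\le L\delta_j$, \eqref{Jf} bounds $f_{\delta_j}$ by a multiple of the corresponding Jacobian. So \eqref{iso} gives
\[
l_{j+1}\le\vartheta l_j+C(j+1)^4l_j^2 .
\]
Fix $\vartheta'\in(\vartheta,2^{-1/2})$. If $\eps_0$ is small, then $l_j\le\eps_0\vartheta'^j$. Using \eqref{Jf} and \eqref{iso} again, $|\{d\le\delta_j\}\cap D|\le C\delta_jj^4\vartheta'^{2j}$. Hence $d^{-2}\in L^{1+c}(D)$.

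Let $\phi=(\cdot-\xi)_+$, and consider the Lipschitz map with differentials $(\omega^\phi,\omega^{\phi^2})$. Its gradient vanishes where $w_2\le\xi$. Where $b=w_2-\xi>0$, set $\vartheta_0=\min(1,b/z)$, so that $b\le C\vartheta_0$. There the gradient is at most $C\vartheta_0^n$ by \eqref{form}, and the Jacobian is at least $cb^2\vartheta_0^{2n}$ by \eqref{var}. The distortion is thus at most $Cd^{-2}$. So either $w_2\le\xi$ a.e.\ in $D$, or $w_2>\xi$ a.e.\ in $D$. The same holds for $w_1$ by symmetry, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Phalf}]
Fix concentric discs $D\Subset D'\Subset D''\Subset H^*$ and $m_0>0$. We claim that for some rescaling, both $w_1$ and $w_2$ have oscillation less than $m_0$ on $D$.

Suppose not, and fix an integer $k$. Dilate the three discs by $2^{-j}$, $1\le j\le k$, and translate them along a unit segment of $\partial H^*$ by the multiples of $2^{-j}$. This gives discs $D_i\subset D_i'\subset D_i''$ of scales $\ell_i$, with bounded overlap and $\sum\ell_i\ge k$. Normalize $\Phi$ to have mean zero on one of them.

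{\it Step 1: $\av_{D_i}\Phi\to0$ in measure in $\xi$, as $\delta\to0$.} This mean is the integral of $\nabla\Phi$ against a bounded, compactly supported field. Let $K_\delta(s)=\delta^{n-1}(s+i\delta)^{-n}$. At a fixed state with $z>0$,
\[
\nabla\Phi=A_1K_\delta(w_1-\xi)+A_2K_\delta(w_2-\xi)+o(1)\quad\text{in }L^1(d\xi),\qquad|A_j|\le Cz^{-n}.
\]
By \eqref{intxi}, \eqref{zn} and dominated convergence, the mean equals $\int K_\delta(s-\xi)\,d\varsigma(s)+o(1)$ in $L^1(d\xi)$, for a finite complex measure $\varsigma$. Since $\int K_1=0$, this integral tends to zero for a.e.\ $\xi$ by Lebesgue's differentiation theorem.

{\it Step 2: A lower bound on each disc.} By Lemma \ref{Llev}, $\av_{D_i'}f_\delta\ge\eps_0$ for a set of $\xi$ of measure at least $m_0$. By \eqref{zn} and Lemma \ref{Ldual}, $\av_{D_i''}z^{-n}\le C$. Take $L$ large, independently of $k$, and then $\delta$ small. By \eqref{intxi} and Step 1, on a subset of measure $m_0/2$ we also have
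\[
\av_{D_i'}(f_\delta\one_{d>L\delta})\le\eps_0/2,\qquad\av_{D_i''}f_\delta\le L,\qquad|\av_{D_i}\Phi|\le\ell_i .
\]
For these $\xi$, \eqref{Jf} gives $\av_{D_i'}J\ge c$. The oscillation of $\Phi$ is at most $C\ell_i$ on some circle between $D_i'$ and $D_i''$. As $J>0$, both components of $\Phi$ obey the maximum principle, so $|\Phi|\le C\ell_i$ on $D_i'$. Therefore $\int d\xi\iint_{D_i'}J/|\Phi|\ge c\ell_i$.

{\it Step 3: An upper bound on the sum.} The field $w/|w|$ on $\R^2$ has divergence $1/|w|$. Pull back its regularization $w/\sqrt{|w|^2+\eps}$ by $\Phi$ and integrate by parts. For every cutoff $\chi\ge0$ this gives
\[
\iint\chi\frac J{|\Phi|}\le C\iint|\nabla\chi||\nabla\Phi| .
\]
Take $\chi=1$ on all the discs, with $|\nabla\chi|\le C2^k$ on a strip of width $C2^{-k}$ along $\partial H^*$ and $|\nabla\chi|\le C$ elsewhere. By \eqref{intxi}, \eqref{zn} and Lemma \ref{Ldual},
\[
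ck\le C\iint|\nabla\chi|z^{-n}\le C,
\]
with constants independent of $k$. This is false for large $k$, and the claim follows.

Now let $D$ exhaust $H^*$ and $m_0\to0$. A subsequence of the corresponding rescalings converges in $H$ to $\one_EV$, for a set $E$ and a constant state $V$. If $V$ is not vacuum, \eqref{Eu} and $\rho\Pi-m^2>0$ give $\nabla\one_E=0$.
\end{proof}

\subsection{Blow-up along Lipschitz curves}

\begin{proposition}\label{Pblow}
Let $U\in\A_T$, let $A\subset(0,T)$ have positive measure, and consider finitely many Lipschitz curves. There are $t_k\in A$ and $\ell_k\to0$ with the following property. For each curve $h$, the functions $U(t_k+\ell_kt,h(t_k)+\ell_ky)$ converge to a constant $V_-$ for $y<st$ and to a constant $V_+$ for $y>st$, where $|s|\le\operatorname{Lip}h$. All $\eta^\psi,q^\psi$ with $\psi''\in L^\infty$ converge in $L^1_{\rm loc}(\R^2)$. In particular the Rankine-Hugoniot relations hold, and $[q-s\eta]\le0$.
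\end{proposition}

\begin{proof}
Use $y-h(t)$ as the space variable, and consider the side $y>0$. For $\psi=\psi_M^\sharp$ and large $M$, the flux $g_M=q^\psi-\dot h\eta^\psi$ satisfies $g_M\ge|\eta^\psi|$ and $g_M\ge c\rho r^3\one_{r\ge2M}$, by (E2). Its weak trace $\bar g_M$ on $y=0$ is a nonnegative measure. By (E2), (A1) and (A2), it decreases to zero as $M\to\infty$. The divergence theorem in a trapezoid gives, for a.e.\ $y$,
\[
\int_{t_1}^{t_2}g_M(t,y)\,dt\le\bar g_M(I)+2\pi_0(I\times(0,y]),\qquad I=[t_1-y,t_2+y].
\]
The fluxes of mass and momentum are bounded by $C_M(1+g_M)$, so their traces are measures too.

Almost every $t_0\in A$ is a density point of $A$, a Lebesgue point of $\dot h$ and of all these traces, and a point where $\pi_0$, restricted to the complement of the curve, has zero one-dimensional density. Choose $t_0$ so that this holds for both sides of every curve, and blow up at $t_0$. By the last inequality and Theorem \ref{CC}, a subsequence converges in the stated sense. After a Galilean transformation, and a reflection on the left side, each side of each limit is a half-plane solution.

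Since $t_0$ is a density point, any common rescaling of these limits is again a limit of blow-ups at points of $A$. By a diagonal argument, so is any limit of such rescalings. Apply Proposition \ref{Phalf} to each side of each curve in turn.
\end{proof}

\section{Construction of the shifts}\label{shift}

\subsection{Fronts and weights}
A \emph{configuration} is a step function $W$ with positions $y_1\le\dots\le y_N$ and states $W_0=U_-,\dots,W_N=U_+$. The front $i$ joins $W_{i-1}$ to $W_i$ along a wave curve of family $j\in\{1,2\}$, and its strength is $\sigma_i=[w_j]$. It is either a shock ($\sigma_i<0$) or a rarefaction with $0<\sigma_i\le2\delta$. Its \emph{proper speed} $s_i^0$ is the Rankine-Hugoniot speed in the first case and $\lambda_j(W_{i-1})$ in the second. Two fronts \emph{approach} if a 2-front lies to the left of a 1-front, or if they have the same family and one of them is a shock.

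Assume that the states lie in a compact set $K$ without vacuum. Weights $a_0,\dots,a_N$ are required to satisfy
\begin{equation}\label{weights}
\frac{a_{i-1}}{a_i}=\Big(1+\frac{|[p]|}\beta\Big)^{\pm1}\ \text{ at a shock},\qquad a_{i-1}=a_i\ \text{ at a rarefaction},
\end{equation}
with the sign $+$ for family 1 and $-$ for family 2. The small number $\beta$ depends only on $K$. The other constants of this section may also depend on bounds for $\sum|\sigma_i|$, $a_i$ and $1/a_i$. We set $\varphi(s)=\min(s^2,|s|)$. Each lemma is stated for one family; the other case follows by reflection.

The first lemma is a variant of estimates in \cite{KVa,GKV} that is uniform in the strength.

\begin{lemma}\label{Lshock}
Let $(U_L,U_R,s^0)$ be a 1-shock in $K$. Set $\eps=p_R-p_L$, $a=1+\eps/\beta$ and
\[
\Omega=\{V:a\eta(V|U_L)-\eta(V|U_R)<\beta^2\eps\}.
\]
If $\beta$ is small, then $|V-U_L|\le C\sqrt\beta$ on $\Omega$. Let $V_-\in\Omega$ and $s\le\lambda_1(V_-)$. Let $V_+$ be joined to $V_-$ by the 1-shock of speed $s$, with $V_+=V_-$ if $s=\lambda_1(V_-)$. Then
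\[
\mathcal G:=q(V_+;U_R)-s\eta(V_+|U_R)-a\big(q(V_-;U_L)-s\eta(V_-|U_L)\big)\le-c\eps\varphi(s-s^0).
\]
\end{lemma}

\begin{proof}
On $\Omega$ we have $\eta(V|U_L)\le C\beta(1+|V-U_L|)$, which gives the first claim. We use the mass flux $j=\rho_-(u_--s)$ as a parameter, and write $j_0$ for that of the given shock. With $v=1/\rho$ and $\tilde\eta=v\eta$,
\[
\mathcal G=\Gamma(V_+,U_R)-a\Gamma(V_-,U_L),\qquad\Gamma(V,W)=j\tilde\eta(V|W)+(p-p_W)(u-u_W).
\]
The jump relations are $[u]=j[v]$ and $[p]=-j[u]$. Differentiating them gives DiPerna's identity
\begin{equation}\label{dip}
\partial_j\Gamma(V_+,U_R)=\tilde\eta(V_-|U_R)-\tilde\eta(V_-|V_+).
\end{equation}
The term $\tilde\eta(V_-|V_+)$ has positive derivative in $j$, since $u_+$ and $v_+$ decrease. The convex function
\[
g(P)=P^{-1/\gamma}-v_-+(P-p_-)/j^2=k(P)(P-p_-)(P-p_+),\qquad k>0,
\]
vanishes at $p_\pm$. An integration by parts gives
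\begin{equation}\label{gam}
\Gamma(V_\pm,W)/j=\tfrac12\big(u_--u_W+(p_--p_W)/j\big)^2+\int_{p_W}^{p_\pm}g .
\end{equation}
We choose $\beta\ll\eps_1\ll\eps_2\ll1$ and distinguish two cases.

{\it Case 1: $\eps\ge\eps_1$.} By \eqref{dip}, for $V_-=U_L$ the function $j\mapsto\Gamma(V_+,U_R)$ has a strict nondegenerate maximum $0$ at $j_0$. Its gradient in $V_-$ also vanishes there. So for $j$ near $j_0$,
\[
\Gamma(V_+,U_R)\le-c(j-j_0)^2+C|V_--U_L|^2,\qquad\Gamma(V_-,U_L)\ge c|V_--U_L|^2.
\]
The second inequality follows from Lax's condition. Together they give the claim, as $a$ is large. For the other $j\le j_0+1$ we have $\Gamma(V_+,U_R)\le-c$, while \eqref{gam} gives $-a\Gamma(V_-,U_L)\le Ca|p_--p_L|^3\le C\sqrt\beta$. For $j\ge j_0+1$, \eqref{dip} gives $\partial_j\mathcal G\le-c$.

{\it Case 2: $\eps\le\eps_1$.} If $p_+\ge p_L+\eps_2$, then again $\partial_j\mathcal G\le-c$. So we may assume $p_+\le p_L+\eps_2$. Then $k$ is constant up to a factor $1+o(1)$, where $o(1)$ is small with $\eps_2$. Set
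\[
d=p_L-p_-,\quad d_+=p_R-p_+,\quad b=u_--u_L-d/j,\quad\Delta=\eps(1/j-1/j_0).
\]
By \eqref{gam},
\[
\mathcal G/j=\tfrac12(b-\Delta)^2-\tfrac a2b^2-G+\frac\eps\beta\int_{p_-}^{p_L}g,\qquad G=\int_{p_L}^{p_R}g-\int_{p_-}^{p_+}g .
\]
Here $G$ is the integral of $|g|$ over the symmetric difference of $[p_L,p_R]$ and $[p_-,p_+]$. Hence
\[
G\ge(\min k)\Big(\frac\eps3(d^2+dd_++d_+^2)+\frac{p_+-p_-}6(d-d_+)^2\Big)\ge c\eps(d^2+d_+^2).
\]

We claim that $\frac\eps\beta\int_{p_-}^{p_L}g\le\frac9{10}G$. The left side is nonpositive unless $d'=p_L-p_+\in(0,d]$. In that case
\[
\int_{p_-}^{p_L}g\le\tfrac13(\max k)\,d'd^2,\qquad G\ge(\min k)\,\eps d'(d+\eps).
\]
The condition $V_-\in\Omega$ reads
\[
\tilde\eta(V_-|U_L)<\beta\big(\tilde\eta(U_L|U_R)/\eps+v_--v_L+(u_--u_L)/j_0+\beta^2v_-\big).
\]
Expanding and completing the square in $u_-$ gives $d^2\le(1+o(1))\beta(2\eps+2d+\beta)$. Treating $d\le2\beta$ and $d\ge2\beta$ separately, we get $d^2/\beta\le(\frac52+o(1))(d+\eps)$. The claim follows, since $\frac56<\frac9{10}$.

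Finally,
\[
\tfrac12(b-\Delta)^2-\tfrac a2b^2\le-\frac{\eps b^2}{4\beta}+C\eps(\beta+\eps)(d^2+d_+^2).
\]
So $\mathcal G\le-c\eps(b^2+d^2+d_+^2)\le-c\eps(s-s^0)^2$.
\end{proof}

\subsection{Truncation of the large states}
The flux $q$ is not controlled by $\eta$, so we modify the entropies at large states. With $P_i(\xi)=a_i(\frac12(\xi-u_i)^2-e'(\rho_i))$, we have $a_i\eta(\cdot|W_i)=\eta^{P_i}+a_ip_i$. Define affine functions $L_i$ by $L_0=0$ and
\[
L_{i-1}-L_i=\begin{cases}\min(a_{i-1},a_i)\,|[p]|\,(\pm1+\xi/\Lambda)&\text{at a shock, with the signs of \eqref{weights}},\\ P_{i-1}-P_i&\text{at a rarefaction}.\end{cases}
\]
Let $\chi_M=\chi(\cdot/M)$ be an even cutoff, equal to $1$ on $[-M,M]$ and supported in $[-2M,2M]$. Set $\psi_i=(1-\chi_M)(L_i-P_i)$ and
\[
\hh_i=a_i\eta(\cdot|W_i)+\eta^{\psi_i},\qquad\qq_i=a_iq(\cdot;W_i)+q^{\psi_i}.
\]
We take $M$ large, and then $\Lambda$ large depending on $M$. We have $\|\psi_i''\|_\infty\le C_1$, with $C_1$ independent of $M$ and $\Lambda$. A front that moves with speed $s$ through the state $V$ contributes
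\[
R_i(V,s)=(\qq_i-s\hh_i)(V)-(\qq_{i-1}-s\hh_{i-1})(V).
\]

\begin{lemma}\label{Lrate}
For small $\delta$, with $c,C$ independent of $M$ and $\Lambda$:

(a) $R_i(V,s)$ is bounded above over all $V$ and all $|s|\le\Lambda$.

(b) For a 1-shock and $V\notin\Omega$, $R_i(V,-\Lambda)\le-c|\sigma_i|\Lambda$.

(c) For a rarefaction and any $V$, $R_i(V,s_i^0)\le C\sigma_i\delta^2$.

(d) For a 2-rarefaction, $V$ in a fixed compact set without vacuum, and $s_i^0\le s\le u$, we have $R_i(V,s)\le C\sigma_i\delta^2-c\sigma_i(s-s_i^0)$.
\end{lemma}

\begin{proof}
(a) The function $L_{i-1}-L_i$ has a positive slope $B$. By (E1), $R_i=-B\Pi+O(1+\rho(1+r))$.

(b) Normalize $a_i=1$. Then $b=ap_L-p_R\ge\eps$. The polynomial $P=P_{i-1}-P_i$ satisfies $P\ge-C\eps$ everywhere and $P\ge\eps$ outside a fixed interval. We have
\[
-R_i(V,-\Lambda)=\Lambda(\eta^\Psi+b)+q^\Psi+O(\eps),\qquad\Psi=\chi_MP+(1-\chi_M)\eps(1+\xi/\Lambda).
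\]
Let $\Psi^0=\chi_MP+(1-\chi_M)\eps$. Then $\eta^{\Psi^0}+b\ge\beta^2\eps$ outside $\Omega$. For $r\le M$ this is the definition of $\Omega$, and for $r>M$ we have $\eta^{\Psi^0}\ge0$ by (E1). So for any $Z$ and $r\le Z$, we get $-R_i\ge\eps(\beta^2\Lambda-C_{M,Z})$.

For $r\ge Z$, write $\Psi=\eps(1+\xi/\Lambda)+\psi$ with $\psi$ compactly supported. The affine part contributes $\eps(\rho(u+\Lambda)^2+p)/\Lambda\ge0$. By (E1), $\psi$ contributes at most $C_MZ^{-1/2}\eps\rho(\Lambda+z)$ in absolute value, and only where $|u|\le2z$. There the affine part is at least $c\eps\rho(\Lambda+z)$. Choose $Z$ large, and then $\Lambda$.

(c) The corrections $\psi_{i-1}$ and $\psi_i$ coincide. Let $\tilde W(\sigma)$ run along the rarefaction curve, so that $\tilde u'=1/2$. Then
\begin{multline*}
\frac d{d\sigma}\big(q(V;\tilde W)-s\eta(V|\tilde W)\big)=-\tfrac12\big(\rho(u-\tilde u)^2+p(\rho|\tilde\rho)\big)\\
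-(\lambda_j(\tilde W)-s)\nabla^2\eta(\tilde W)\tilde W'\cdot(V-\tilde W).
\end{multline*}
For $s=s_i^0$, \eqref{tri} bounds this by $-c\eta+C\delta(\eta+\sqrt\eta)\le C\delta^2$.

(d) For $s=u$ the same derivative equals $-\frac12(\theta\tilde\rho\tilde z(u-\tilde u)+p-\tilde p)$. Since $u-\tilde u\ge\theta\tilde z-C\delta$ and $\theta^2\tilde\rho\tilde z^2=\gamma\tilde p$, it is at most $-c$. As $R_i$ is affine in $s$, we conclude by interpolating with (c).
\end{proof}

\subsection{Main proposition}
Let $U\in\A_T$. For fixed states and weights, and ordered positions $\mathbf y$, set
\[
F(t,\mathbf y)=\sum_{i=0}^N\int_{y_i}^{y_{i+1}}\hh_i(U(t))\,dy-C_1\pi_M((0,t]\times\R),
\]
where $y_0=-\infty$ and $y_{N+1}=\infty$. By (A1) and (A2), $F$ differs from $\int a\,\eta(U|W)\,dy$ by at most some $\omega(M)\to0$.

\begin{proposition}\label{Pshift}
Let $\eps>0$, and suppose that no adjacent approaching fronts touch at time $t_0$. There are ordered $\Lambda$-Lipschitz positions $\mathbf y(t)$, starting from the given ones and defined until two such fronts touch or until $T$, such that
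\[
F(t,\mathbf y(t))+c\int_{t_0}^t\sum_i|\sigma_i|\varphi(\dot y_i-s_i^0)\le F(t_0,\mathbf y(t_0))+C\delta^2(t-t_0)+\eps .
\]
\end{proposition}

\begin{proof}
A \emph{step} from $(t,\mathbf y)$ leads to $(t+\tau,\mathbf y+\tau\mathbf s)$, where $|s_i|\le\Lambda$ and the new positions are ordered. Use (A2) and (A3) with mollified fronts. By Lemma \ref{Lrate}(a), every step satisfies
\begin{equation}\label{lip}
F(t+\tau,\mathbf y+\tau\mathbf s)\le F(t,\mathbf y)+C'\tau,
\end{equation}
where $C'$ may depend on all the parameters. The function $F$ is right-continuous in $t$ and equicontinuous in $\mathbf y$. By \eqref{lip} it is lower semicontinuous. Put
\[
\mathcal L(\mathbf s)=c\sum|\sigma_i|\varphi(s_i-s_i^0)-C\delta^2-\eps',
\]
and call a step \emph{good} if $F(t+\tau,\mathbf y+\tau\mathbf s)+\tau\mathcal L(\mathbf s)<F(t,\mathbf y)$.

Consider the points with $t\le T-1/k$ and $|\mathbf y|\le k$ at which adjacent approaching fronts are at least $1/k$ apart. Let $Z_k$ be the set of those that admit no good step with $\tau<1/k$. It is compact. Indeed, the endpoint of a step is a limit of endpoints reachable at the same time from nearby points: project each coordinate on its allowed interval, which preserves the order. By semicontinuity, a good step therefore persists at nearby points.

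{\it Step 1: A $\Lambda$-Lipschitz curve lies in $Z_k$ only for a null set of times.} Suppose not. Restrict to a set of times of positive measure on which the fronts form fixed clusters of coinciding positions, a fixed distance apart. Apply Proposition \ref{Pblow} to these clusters. We choose speeds in a cluster whose limit is $(V_-,V_+,s)$.

No approaching fronts touch, so the cluster consists of 1-fronts followed by 2-fronts. Each of the two groups is a single shock or contains only rarefactions. A 1-shock receives the speed
\[
s_i=\begin{cases}-\Lambda&\text{if }V_-\notin\Omega,\\ s&\text{if }V_-\in\Omega,\ V_-\ne V_+\text{ and }s<\lambda_1(V_-),\\ \lambda_1(V_-)&\text{otherwise}.\end{cases}
\]
In the middle case $(V_-,V_+)$ is a 1-shock. A 2-shock is treated symmetrically, using $V_+$. A rarefaction keeps its proper speed, unless a shock of the cluster would overtake it; then it takes the speed of that shock. These speeds are ordered.

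If $V_-\ne V_+$, a 1-shock has $s_i\le s$ and a 2-shock has $s_i\ge s$. So there is an index $l$ such that $s_i\le s$ for $i\le l$ and $s_i\ge s$ for $i>l$. We choose it so that a 1-shock and the fronts it pushes are in the first group, while a 2-shock and the fronts it pushes are in the second. If $V_-=V_+$, any $l$ will do.

Take generic $0<\tau_1<\tau_2<1$, and let $\chi(y)$ be a cutoff equal to $1$ on $[-2\Lambda,2\Lambda]$ in the rescaled variables. Split $F$ into the parts weighted by $\chi$, one for each cluster, and the rest. By (A2) and (A3), the increment of the rest is at most the sum of the terms $-\iint\chi_y\qq$. All the remaining integrals converge by Proposition \ref{Pblow}. The term $C_1\int\chi\,d\pi_M$ dominates the production of $\eta^{\psi_l}$ at the jump. So in the limit, the rescaled increment of $F$ from $\tau_1$ to $\tau_2$ is at most $\tau_2-\tau_1$ times the sum over the clusters of
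\[
\sum_{i\le l}R_i(V_-,s_i)+\sum_{i>l}R_i(V_+,s_i)+a_l[q-s\eta].
\]
If a shock is in the middle case, its $R_i$ and the last term add up to $a_l\mathcal G$. This occurs for at most one shock of the cluster. Otherwise we drop the last term, which is nonpositive. By Lemmas \ref{Lshock} and \ref{Lrate}, the total is at most $-\mathcal L(\mathbf s)-\eps'$. On $[0,\tau_1]$ we use \eqref{lip}. For small $\tau_1$ this gives a short good step from a point of $Z_k$, a contradiction.

{\it Step 2: Construction of the curve.} The ordered $\Lambda$-Lipschitz curves from the initial point form a compact set. So the time they spend near $Z_k$ tends to zero uniformly as the neighborhood shrinks. Hence $\bigcup Z_k$ lies in an open set $O$ in which each of them spends time at most $\eps'$. (This is the width argument familiar from \cite{ACP}.)

Now concatenate steps of duration at most $\eps'$, short enough that no approaching fronts meet. Outside $O$ take a good step. Inside $O$ take a step with $\mathbf s=0$ that stays in $O$. At the end of each step,
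\[
F(t,\mathbf y(t))+\int_{t_0}^t\mathcal L(\dot{\mathbf y})\le F(t_0,\mathbf y(t_0))+C'\,|\{t'\le t:(t',\mathbf y(t'))\in O\}| .
\]
By semicontinuity, this inequality passes to increasing limits of $t$. By Zorn's lemma there is a maximal such curve, and it ends only at a collision or at $T$. Within a step, \eqref{lip} adds at most $C'\eps'$. Take $\eps'$ small.
\end{proof}

\section{Front tracking with large waves}\label{front}

In a \emph{front tracking}, the fronts of a configuration move in order along arbitrary uniformly Lipschitz curves. When two adjacent approaching fronts touch, they are replaced by the waves of their Riemann problem, one pair at a time. An outgoing rarefaction of strength $\sigma>2\delta$ is cut into $\lceil\sigma/\delta\rceil$ equal fronts. The \emph{amount} of an interaction is $I=|\sigma\sigma'|$, increased by $\min(|\sigma|,|\sigma'|)$ if a shock meets a rarefaction of its own family. The \emph{motion} is $\mathcal M=\int\sum|\sigma_i||\dot y_i|\,dt$.

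Interactions may accumulate. Lemma \ref{Lglimm} bounds $\sum I$ and the number of fronts created. So along an infinite sequence of interactions, the weaker incoming strength tends to zero. We then pass to a convergent subsequence of configurations, delete the fronts of zero strength, and continue. A front is lost each time, so this happens finitely often. The estimates below pass to these limits.

\subsection{Interaction estimates}
Fix $\bar U^0\in\mathcal D$. To each $y_0\in[-\infty,\infty]$ the proofs below assign a small $\eps>0$, depending only on $\bar U^0(y_0\pm)$. Choose an interval around $y_0$, called a \emph{window}, in which the variation of $\bar U^0$ off $y_0$ is at most $\eps$. Choose also a strictly smaller interval around $y_0$, its \emph{core}. Finitely many cores cover $[-\infty,\infty]$.

By sampling $\bar U^0$, take a step function within $\delta$ of it in $L^2$. We keep the one-sided limits at the centers $y_0$ and the bounds on the variation in the windows. Resolving its jumps gives a configuration $W_\delta^0$. We assume that $\delta$ is smaller than each $\eps$.

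\begin{lemma}\label{Lglimm}
There are $\mathcal M_0,C>0$ and a compact set $K$ without vacuum, independent of $\delta$, with the following property. As long as a front tracking from $W^0_\delta$ has $\mathcal M\le\mathcal M_0$, its Riemann problems are solvable with states in $K$, $\sum|\sigma_i|+\sum I\le C$, and at most $C/\delta$ fronts are added by cutting.
\end{lemma}

\begin{proof}
Fix a window. The total strength that crosses a point $b$ has integral $\mathcal M$ in $b$. So we may shrink the window, keeping the core inside, so that the strength crossing its ends is at most $\eps$.

Call \emph{main} the fronts issued from $y_0$, and \emph{small} the other fronts in the window. After an interaction with a main front, the outgoing fronts of its family are main, except that a rarefaction turned into a shock becomes small. Two main fronts never approach. Let $S_i$ be the total absolute strength of the main 1-fronts to the right of front $i$ and of the main 2-fronts to its left. Define
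\[
\Upsilon=\sum_{\text{small}}e^{K_0S_i}|\sigma_i|+K_1\sum_{\text{small, approaching}}|\sigma_i\sigma_{i'}| .
\]
Assume inductively that $\Upsilon\le C\eps$ and that the states are near those of the Riemann solution at $y_0$. We use Glimm's estimate \cite{Br}: when two weak fronts interact, the signed strength in each family changes by $O(|\sigma\sigma'|)$. Let $\sigma$ be a small front. There are four cases.

1. It meets another small front. The quadratic term decreases and dominates if $K_1$ is large.

2. It meets a main front $\sigma'$ of the other family, or a main shock $\sigma'$ of its own family from the outer side. The outgoing small wave has strength at most $(1+C|\sigma'|)|\sigma|$ and lies on the inner side. There the weight is smaller by the factor $e^{-K_0|\sigma'|}$. Take $K_0$ large.

3. It meets a main shock of its own family from the inner side. Along a 1-shock curve $u$ decreases and $z$ increases, so $|dw_2/dw_1|<1$; the 2-shock curve is symmetric. Hence the reflected wave has strength at most $\vartheta|\sigma|$ with $\vartheta<1$, and it has the same weight.

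4. It is a shock and meets a main rarefaction $\sigma'$ of its own family. The small strength decreases by $(1-C\eps)\min(|\sigma|,\sigma')$ at least.

In cases 2--4 the main strength changes by $O(I)$. The effect on the weights and on the quadratic term is $O(\eps I)$. So $\Upsilon$ decreases by $cI$ at each interaction. Fronts entering the window add at most $C\eps$. Thus
\begin{equation}\label{win}
\Upsilon+\sum I\le C\eps\quad\text{in the window}.
\end{equation}
In the variables $(w_1,w_2)$ a rarefaction is a translation. So \eqref{win} implies that the states next to a main front stay within $C\eps$ of those next to its ancestor at time $0$. It also implies that all states are within $C\eps$ of the Riemann solution, which closes the induction.

Finally, $\sum(\sigma_i-\delta)_+$ grows by $O(I)$ at an interaction, and decreases by at least $\delta/2$ for each added front.
\end{proof}

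\subsection{The $L^1$ estimate}

\begin{lemma}\label{LL1}
Let $W^1,W^2$ be front trackings from $W_\delta^0$ on $[0,t_1]$. Set $\mathcal R=\delta t_1+\int_0^{t_1}\sum|\sigma_i||\dot y_i-s_i^0|\,dt$, where the sum runs over the fronts of both. If $t_1+\mathcal R\le c$, then $\|W^1(t_1)-W^2(t_1)\|_{L^1}\le C\mathcal R$.
\end{lemma}

\begin{proof}
{\it Step 1: Mass coordinates.} Write each $W^k$ as $(v^k,u^k)$ in its own mass coordinate $x$, with a common normalization at the far left. Let $c(v,v')=\sqrt{-[p]/[v]}$, which decreases in each argument. The proper speed of a front is now $\kappa_i=\mp c(v_{i-1},v_i)$. We have
\[
|\dot x_i-\kappa_i|\le C\Big(|\dot y_i-s_i^0|+\sum_{i'}|\sigma_{i'}||\dot y_{i'}-s_{i'}^0|+\delta\Big),
\]
so $\int\sum|\sigma_i||\dot x_i-\kappa_i|\,dt\le C\mathcal R$. The two maps $x\mapsto y$ differ by at most $\|v^1-v^2\|_{L^1}$, and the total variations are bounded. It therefore suffices to prove the estimate in the variable $x$. The proof of Lemma \ref{Lglimm} applies in this variable, with windows common to $W^1$ and $W^2$.

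Let $t_2=\mathcal R/\min\eps$. Up to time $t_2$, the distance is bounded by the two motions, hence by $C\mathcal R$. From now on $t\ge t_2$.

{\it Step 2: Location of the main waves.} Fix a window, centered at $x=0$. For a main front let $\kappa_i^0$ be the proper speed of its ancestor, so that $|\kappa_i-\kappa_i^0|\le C\eps$. The function
\[
t'\mapsto\sum_{\text{main}}|\sigma_i|\min\big(t,|x_i(t')-\kappa_i^0t'|\big)
\]
vanishes at $0$. By \eqref{win}, it grows by at most $C(\eps t+\mathcal R)\le C\eps t$ on $[0,t]$. So $|x_i/t-\kappa_i^0|\le\sqrt\eps$, except for main rarefactions of total strength $C\sqrt\eps$. By genuine nonlinearity, the strength of the main $j$-rarefactions to the left of any point is then within $C\sqrt\eps$ of its value in the exact Riemann solution.

Call \emph{gap} the interval between the two copies of a main shock. Outside the gaps, $|W^1-W^2|\le C\sqrt\eps$. In a gap, $W^1$ and $W^2$ are within $C\sqrt\eps$ of the two states of that shock.

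{\it Step 3: The functional.} With $c=c(v^1,v^2)$, set $c_{1,2}=\mp c$ and $b_{1,2}=u^1-u^2\pm c\,(v^1-v^2)$. Let $V_j^k(x)$ be the absolute strength of the $j$-fronts of $W^k$ in the window to the left of $x$, main shocks excluded. Let $T_1$ and $B_1$ be the absolute strengths of the small 2-fronts and of the main 2-rarefactions to the left of $x$, counting both front trackings. Define $T_2,B_2$ likewise with the 1-fronts to the right. Put
\[
A_j=g_j\exp\Big(K_2B_j+K_3T_j+K_3\sgn(b_j)(V_j^1-V_j^2)\Big).
\]
If there is a main 1-shock, $(g_1,g_2)$ equals $(K_5,K_5)$ to the left of its gap and $(K_4^{-1},K_4)$ in the gap. A main 2-shock is treated symmetrically. Elsewhere $g_j=1$. We choose $K_4,K_5,K_2,K_3$ large in this order, and then $\eps$. By Step 2, the terms with $K_3$ are $O(K_3\sqrt\eps)$, which is small.

Let $\chi$ be a cutoff supported in the window and equal to $1$ on the core, and let $\Psi=\int\chi\sum_jA_j|b_j|\,dx$. At a front of proper speed $\kappa$, set $F_j=(c_j-\kappa)b_j$, with one-sided values $F_j^l,F_j^r$. Coinciding fronts of $W^1$ and $W^2$ are put in any order. Between interactions,
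\[
\Psi'\le\sum_i\chi(x_i)(E_1+E_2)+C\sum_i|\sigma_i||\dot x_i-\kappa_i|+C\|W^1-W^2\|_{L^1},
\]
where $E_j=[A_j|b_j|(c_j-\kappa)]$ is the jump at the front. The Rankine-Hugoniot relations read
\begin{equation}\label{scat}
[F_1+F_2]=0,\qquad[(F_1-F_2)/c]=0,
\end{equation}
up to $O(\sigma^2)$ at a rarefaction. We claim that $E_1+E_2\le C\sigma_+^2$. By symmetry we consider a 1-front of $W^1$.

{\it Step 4: Main shocks.} At the left end of the gap, $c_j^l>\kappa$ for both $j$. By \eqref{scat}, $E_1+E_2\le(CK_4-K_5/2)(|F_1^l|+|F_2^l|)\le0$. At the right end, $c_1^r<\kappa$, and \eqref{scat} gives
\[
|F_2^r|\le\frac{|c^r-c^l|}{c^r+c^l}|F_1^r|+2|F_2^l|,\qquad|F_1^l|\le|F_1^r|+|F_2^r|+|F_2^l| .
\]
The exponential factors are close to $1$ there. So for large $K_4$,
\[
E_1+E_2\le A_2^r|F_2^r|+A_1^l|F_1^l|-A_1^r|F_1^r|-A_2^l|F_2^l|\le0 .
\]

{\it Step 5: Other fronts.} Let $\mathcal N=|F_1^l|+|F_2^l|+\sigma_+$. By \eqref{scat}, $|[F_j]|\le C|\sigma|\mathcal N$. In particular, if $F_j^lF_j^r\le0$, both values are $O(|\sigma|\mathcal N)$. In this step $c,C$ do not depend on $K_2,K_3$, and $A_j=A_j^l$. Since $c_2>\kappa$,
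\begin{equation}\label{E2}
E_2\le|\sigma|A_2(-cK|F_2^l|+C\mathcal N),
\end{equation}
where $K=K_2$ for a main rarefaction and $K=K_3$ for a small front. We show that
\begin{equation}\label{E1}
E_1\le|\sigma|A_1(-cK_3|F_1^l|+C\mathcal N).
\end{equation}
Let $v^l,v^r$ be the values of $v^1$ at the front. Then $c_1^l-\kappa$ has the sign of $v^2-v^r$, and $c_1^r-\kappa$ has the sign of $v^2-v^l$.

Suppose first that $v^2$ lies between $v^l$ and $v^r$. For a shock, $E_1\le-A_1|F_1^l|$. For a rarefaction, $|F_1|\le C\sigma(|b_2|+\sigma)\le C\sigma\mathcal N$ on both sides. In both cases \eqref{E1} holds.

Otherwise $c_1-\kappa$ has the sign of $v^2-v^1$ on both sides. We may assume that $b_1$ keeps a strict sign across the front. If this is the sign of $v^1-v^2$, the jump of $V_1^1$ gives \eqref{E1}. If not, then $|b_1|\le|b_2|$, so the front is not in the gap of a 1-shock. Outside the gaps $|c_1-\kappa|\le C\sqrt\eps$, and in the gap of a 2-shock $|b_1|\le C\sqrt\eps|b_2|$. Either way $|F_1^l|\le C\sqrt\eps\,\mathcal N$, and \eqref{E1} follows.

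At a main 1-rarefaction, $B_1\le C\sqrt\eps$ by Step 2. So $A_1/A_2$ is bounded there independently of $K_2$. At any front, $A_1/A_2$ and its inverse are bounded independently of $K_3$. Adding \eqref{E2} and \eqref{E1} proves the claim.

{\it Step 6: Conclusion.} An interaction changes $\log A_j$ by $O(I)$, and a front crossing an end of the window changes it by $O(|\sigma|)$. The sum of these changes is bounded. Also $\sum(\sigma_i)_+^2\le C\delta$. The sum of $\Psi$ over the windows is comparable to $\|W^1-W^2\|_{L^1}$. Gronwall's lemma on $[t_2,t_1]$ ends the proof.
\end{proof}

\section{Proofs of the main theorems}\label{end}

\subsection{Proof of Theorem \ref{T2}}
Let $T\le T_0$ and $U\in\A_T$, with $\int\eta(U(0)|\bar U^0)\,dy<\E\le2c$. We claim that for all small $\delta$ there is a front tracking from $W_\delta^0$ such that, for every $t<T$,
\begin{equation}\label{track}
\int\eta(U(t)|W(t))\,dy+\int_0^t\sum|\sigma_i|\varphi(\dot y_i-s_i^0)\le C\E .
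\end{equation}

Take $K$ from Lemma \ref{Lglimm} and $\beta$ from Lemma \ref{Lshock}. Let $\log a(t,y)$ be the sum of $\log(1+|[p]|/\beta)$ over the 1-shocks to the right of $y$ and the 2-shocks to its left, minus $K_6\sum I$ over the past interactions. Then \eqref{weights} holds. While $\mathcal M\le\mathcal M_0$, the weight is bounded above and below. An interaction changes the sum over the shocks by $O(I)$. So for large $K_6$, the weight does not increase at an interaction.

At an interaction, the coefficients of $P_i$ and $L_i$ change by $O(I)$ away from the collision point. Hence $F$ increases by at most $CI\omega(M)$. Between interactions we move the fronts by Proposition \ref{Pshift}, with errors $\eps$ whose sum is at most $\E$. Fix $M$ with $\omega(M)\le\E$, and then $\Lambda$. This gives \eqref{track} as long as $\mathcal M\le\mathcal M_0$. Since $|s|\le\varphi(s)+\sqrt{\varphi(s)}$, it follows that
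\begin{equation}\label{defect}
\int_0^t\sum|\sigma_i||\dot y_i-s_i^0|\le C(\E+\sqrt{t\E}).
\end{equation}
So $\mathcal M\le C(T_0+c)<\mathcal M_0$ if $T_0$ and $c$ are small, and the construction reaches $T$. This proves the claim.

Let $\bar U$ be an inviscid limit with datum $\bar U^0$ for constant $\mu$. By Proposition \ref{Plim}, \eqref{track} applies to it for every $\E>0$. So $\bar U$ is a BV solution on $[0,T_0)$.

Now let $U$ be as in the theorem. Apply \eqref{track} to $U$ and to $\bar U$, with $\E=2\E_0$ and the same $\delta\le\E$. By \eqref{defect} and Lemma \ref{LL1}, the two front trackings are within $C(\E+\sqrt{t\E})$ of each other in $L^1$. This gives \eqref{holder}, and \eqref{tri} gives the last assertion. \qed

\subsection{Proof of Theorem \ref{T1}}
We first check that $\bar U(t_0)\in\mathcal D$ for each $t_0<T$. Suppose that the Riemann solution $\tilde U$ of one of its jumps contains vacuum. Blowing up $\bar U$ at that jump gives a BV solution with the same Riemann data and with density bounded below. Set $\tilde u=y/t$ in the vacuum. Then $\tilde u$ and $e'(\tilde\rho)$ are locally Lipschitz for $t>0$, and $\tilde u_y\ge0$. The usual relative energy inequality
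\[
\eta(U|\tilde U)_t+q(U;\tilde U)_y\le-\tilde u_y\big(\rho(u-\tilde u)^2+p(\rho|\tilde\rho)\big)\le0
\]
shows that the blow-up equals $\tilde U$, a contradiction.

To prove (ii), let $E_k(t)=\int\eta(U_k(t)|\bar U(t))\,dy$. By Proposition \ref{Plim}, $E_k(0)\to0$. The comparison in the previous proof used only that both solutions belong to $\A_T$. So if $E_k(t_0)\to0$, then $E_k\to0$ uniformly on some interval $[t_0,t_0+\tau]$ with $\tau>0$.

Let $t^*$ be the supremum of the times $t$ such that $E_k\to0$ uniformly on $[0,t]$, and suppose that $t^*<T$. Choose a smooth $V(y)$, equal to $U_\pm$ far away, with values in a fixed compact set without vacuum and $\|V-\bar U(t^*)\|_{L^2}^2\le\eps$. By (A3) and \eqref{Eu},
\[
\frac d{dt}\int\eta(U_k|V)\,dy\le C_V\Big(1+\int\eta(U_k|V)\,dy\Big).
\]
Start from a time $t<t^*$ close to $t^*$, and use \eqref{tri} and the continuity of $\bar U$ in $L^2$. We obtain $\limsup_k\sup_{[t,t^*]}E_k\le C\eps$. So $E_k\to0$ uniformly on $[0,t^*]$, and then beyond $t^*$. This contradiction proves (ii).

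By (ii), every inviscid limit with datum $\bar U(0)$ equals $\bar U$. With Proposition \ref{Plim}, this gives (i). \qed

\subsection{Proof of Theorem \ref{T3}}
Let $U$ be the limit in Proposition \ref{Plim}. By the energy bound, the mass coordinates converge locally uniformly to that of $U$, which we denote by $x(t,y)$. The measures $v^\nu dx$ and $u^\nu dx$ are the images of $dy$ and $m^\nu dy$. They converge to the images of $dy$ and $m\,dy$. Hence $v_a=1/\rho$, and $v_s$ is the image of $\one_{\rho=0}\,dy$.

If $\E_0=0$, Theorem \ref{T1} applies and we take $X_i=0$. Otherwise apply Proposition \ref{Pshift} to the two shocks, which do not approach. Then \eqref{track} holds with $\E=2\E_0$ on all of $[0,T)$, without smallness and with $C$ independent of $T$. After a change of variables, it is the required estimate with the shocks placed at $x_i(t)=x(t,y_i(t))$.

Let $t'<t$ and $\ell=t-t'+\E_0$. On $[t',t]$, the front $y_i$ stays within $C\sqrt{\ell\E_0}$ of a line of slope $s_i^0$. Integrate $dx=\rho\,dy-m\,dt$ along a path that leaves the front horizontally on its outer side, runs parallel to this line at a distance $b$, and returns horizontally. Average over $b\in[C\ell,2C\ell]$. By \eqref{tri} and \eqref{track},
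\[
|x_i(t)-x_i(t')-\kappa_i(t-t')|\le C\sqrt{\ell\E_0}.
\]
Let $X_i$ interpolate $x_i(t)-\kappa_it$ linearly between the multiples of $L\E_0$, and be constant after the last one. Then $|\dot X_i|\le C/\sqrt L\le|\kappa_i|/2$ for large $L$, and $|X_i(t)|\le C\sqrt{t\E_0}$. The shocks have been moved by at most $C\E_0$. By \eqref{tri}, this only changes the constant in the estimate. \qed

\end{document}
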